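\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\Glue}{\mathsf{Glue}}
\newcommand{\Pat}{\mathsf{Pat}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{Exponential decay of the volume for Bernoulli percolation on $\Z^d$:
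an almost polynomial rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Bernoulli percolation on $\Z^d$ with parameter $p_c-\varepsilon$, the volume of a cluster has an exponential tail. We prove that, for every $d\ge3$, the rate of decay is at least $\varepsilon^{C\log\log(1/\varepsilon)}$. The rate is expected to be a power of $\varepsilon$, and the best previous bound in dimension three was $\exp(-C\varepsilon^{-2})$. The main step is to show that the critical one-arm probability is at most $n^{-c/\log\log n}$. The proof is an induction on scales based on the Kozma--Nitzan inequality and on ghost fields.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

We study \textit{Bernoulli bond percolation} on the hypercubic lattice $\Z^d$, $d\ge3$. Under $\Pro_p$, the edges are open with probability $p$, independently. We write $\calC_0$ for the cluster of the origin, $p_c$ for the critical probability, and
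\[
\psi_n(p)=\Pro_p\big[|\calC_0|\ge n\big].
\]
For $p<p_c$, $\psi_n(p)$ decays exponentially in $n$. Our main result bounds the rate of this decay in terms of $p_c-p$. We set $\lambda(x)=\log\log(x+16)$.

\begin{theorem}\label{thm:main}
There exist $c,C>0$, depending only on $d$, such that for every $p=p_c-\varepsilon<p_c$,
\[
\forall n\ge1,\quad \psi_n(p)\le C\,n^{-c/\lambda(n)}\exp\big(-\varepsilon^{C\lambda(1/\varepsilon)}\,n\big).
\]
\end{theorem}

Exponential decay with an unspecified rate is due to Menshikov \cite{Men86} and to Aizenman and Barsky \cite{AB87}, in combination with \cite{Kes81,AN84}. Hutchcroft \cite{Hut20a} and Vanneuville \cite{Van23} gave direct proofs, valid on all transitive graphs, which bound the rate in terms of the tail of the \textit{critical} cluster. The rate is therefore at least a power of $\varepsilon$ whenever this tail is known to decay polynomially. This is the case on $\Z^2$ (see \cite{Gri99}), on $\Z^d$ with $d\ge11$ \cite{HS90,FH17}, and on unimodular transitive graphs of exponential growth \cite{Hut20b}.

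For $3\le d\le10$, the best bound that we know of is $\exp(-C\varepsilon^{-2})$. It follows from \cite{AN84} and from the estimate of the correlation length by Duminil-Copin, Kozma and Tassion \cite{DKT21}. In the other direction, $\psi_n(p_c)$ is at least a power of $n$, and the mean volume at $p_c-\varepsilon$ is at least $c/\varepsilon$ (see \cite{Gri99}). So Theorem \ref{thm:main} has the optimal form up to the two factors $\lambda$, which we have not been able to remove.

\medskip

Theorem \ref{thm:main} comes from the following \textit{critical} estimate. Let $\Arm_r$ be the event that $0$ is connected to a vertex at distance $r$ for the sup norm, and let $\theta_r=\Pro_{p_c}[\Arm_r]$.

\begin{theorem}\label{thm:arm}
There exist $c,C>0$, depending only on $d$, such that
\[
\forall n\ge1,\quad \theta_n\le C\,n^{-c/\lambda(n)}.
\]
\end{theorem}

That $\theta_n\to0$ in every dimension is a recent result. Kozma and Nitzan \cite{KN24} reduced it to an inequality on finite graphs (Theorem \ref{thm:KN} below), which was proven in 2026, see \cite{Led26,Ope26} and the expositions \cite{Bla26,Gou26}. These arguments are qualitative, and we are not aware of an earlier rate of convergence for $3\le d\le10$. Pei \cite{Pei26} has obtained a power law for the FK-Ising model on $\Z^3$; for Bernoulli percolation, his result is conditional on a power law for the two-point function.

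To pass from Theorem \ref{thm:arm} to Theorem \ref{thm:main}, we use a \textit{ghost field} of intensity $h>0$. This is a random set $\calG$, independent of the edges, that contains each vertex independently with probability $1-e^{-h}$. Let $m_h(p)$ be the probability that $\calC_0$ meets $\calG$. By \cite[Theorem 2]{Van23}, for all $p\in(0,1)$, $h>0$ and $n\ge0$,
\begin{equation}\label{eq:van}
\psi_n\big(p(1-m_h(p))\big)\le\frac{\psi_n(p)}{1-m_h(p)}\,e^{-hn}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} by using Theorem \ref{thm:arm}]
If $|\calC_0|\ge n$, then $\Arm_r$ holds with $r=\lfloor n^{1/d}/2\rfloor$. Hence $\psi_n(p_c)\le Cn^{-c/\lambda(n)}$, with new constants. Let $N=\lceil\varepsilon^{-C'\lambda(1/\varepsilon)}\rceil$. If $C'$ is large enough, then $\psi_N(p_c)\le\varepsilon/2$ for all small $\varepsilon$. With $h=\varepsilon/(2N)$, we obtain
\[
m_h(p_c)\le hN+\psi_N(p_c)\le\varepsilon .
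\]
So $p_c(1-m_h(p_c))\ge p$, and \eqref{eq:van} gives $\psi_n(p)\le2\psi_n(p_c)e^{-hn}$. This is the result for small $\varepsilon$. The other values are covered by increasing $C$, since $\psi_n$ is non-decreasing and $\varepsilon\le p_c\le1/2$.
\end{proof}

We also obtain bounds on the usual near-critical quantities. Let $\xi(p)$ be the correlation length, defined by $1/\xi(p)=\lim_r-\frac1r\log\Pro_p[\Arm_r]$.

\begin{theorem}\label{thm:cor}
There exist $c,C>0$, depending only on $d$, such that for every $\varepsilon\in(0,p_c)$,
\[
\max\big\{\xi(p_c-\varepsilon),\ \E_{p_c-\varepsilon}|\calC_0|\big\}\le C\varepsilon^{-C\lambda(1/\varepsilon)}
\quad\text{and}\quad
\Pro_{p_c+\varepsilon}\big[|\calC_0|=+\infty\big]\le C\varepsilon^{c/\lambda(1/\varepsilon)}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:cor} by using Theorems \ref{thm:main} and \ref{thm:arm}]
For the first bound, use that $\Pro_p[\Arm_r]\le\psi_r(p)$ and $\E_p|\calC_0|=\sum_{n\ge1}\psi_n(p)$. For the second, the monotone coupling gives $\Pro_{p_c+\varepsilon}[\Arm_r]\le\theta_r+d(2r+1)^d\varepsilon$, and we take $r=\lceil\varepsilon^{-1/(2d)}\rceil$.
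\end{proof}

\noindent\textbf{Organization of the paper:}
\begin{itemize}
\item Section \ref{sec:ideas} describes the argument informally.
\item Section \ref{sec:gen} contains a criterion that holds on every finite graph, and Section \ref{sec:proof} uses it to prove Theorem \ref{thm:arm}.
\item Section \ref{sec:persp} discusses what the method does not give.
\end{itemize}

\section{The ideas behind the proof}\label{sec:ideas}

If $\theta_n$ decays too slowly, then there is a scale $R$ such that $\theta_{R/k}\le k^a\theta_R$ for every $k$, with $a$ very small. A typical vertex with an arm of length $R/k$ is then a good \textit{seed}: given what it sees up to that distance, it reaches distance $R$ with probability about $k^{-a}$ or more. The seeds of \cite{GM90,KN24} are completely open boxes, which are exponentially rare. We use typical seeds instead, and this is the source of the quantitative gain.

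The difficulty is that the cluster that we want to extend need not be typical. We prove two statements together, by induction from large to small values of $k$:
\begin{itemize}
\item \textit{Patterns:} a cluster that travels far enough contains many copies of any local pattern that is not too rare among vertices with a long arm. In particular, it contains seeds.
\item \textit{Gluing:} such a cluster is connected to a given target with a probability that is a power of $1/k$, rather than a power of $\theta_R$.
\end{itemize}
The first statement implies the second by the Kozma--Nitzan inequality. The second, for larger values of $k$, implies the first by a ghost field and mass transport argument. The induction stops when $k$ is of order $\log^2n$. If $a$ is a small multiple of $1/\log\log n$, then the seeds at this last scale succeed with probability close to $1$. A renormalization then produces an infinite cluster in a slab at $p_c$, which is impossible.

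The use of conditional connection probabilities to define relays, the steering in Section \ref{sec:proof}.D and the renormalization in Section \ref{sec:proof}.F are taken from \cite[Section 4]{KN24} and \cite{Ope26}, which build on \cite{GM90}. The new parts are Lemma \ref{lem:main} and the induction.

\section{A general criterion to glue a cluster to a target}\label{sec:gen}

\paragraph{A. The Kozma--Nitzan inequality.} In this section, $\omega$ is a bond percolation on a finite graph, whose edges are independent with arbitrary parameters in $[0,1]$, and $o$ is a fixed vertex. We write $\bP$ for the probability and $\omega_W$ for the restriction of $\omega$ to a set of edges $W$. We use the following form of \cite[Conjecture 1]{KN24}. It is the `joint connection comparison' of \cite[Section 2]{Ope26}; see also \cite{Led26,Bla26,Gou26}.

\begin{theorem}\label{thm:KN}
For all sets of vertices $A\ne\emptyset$ and $T$,
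\[
\bP[o\lr A,\ o\lr T]\ge\bP[o\lr A]\,\min_{x\in A}\bP[x\lr T].
\]
\end{theorem}

From now on, the target $T$ may be random. We fix a set of edges $D$ and a ghost field $\calG$, and we assume that $T$ is a function of $(\omega_D,\calG)$. A connection holds \textit{off $D$} if it uses no edge of $D$.

\begin{definition}
An event $H$ is \textit{glued to $T$ with strength $v\in[0,1]$ and error $\eta$} if
\begin{equation}\label{eq:glued}
\bP[o\lr T]\ge\frac{v^2}{4}\,\bP[H]-\eta
\qquad\text{and}\qquad
\bP[H,\ o\nlr T]\le2\sqrt{1-v}+\eta .
\end{equation}
\end{definition}

The first inequality will be used for small $v$, and the second for $v$ close to $1$. If an event $H'$ is glued with error $\eta$, then any event $H$ is glued with the same strength and with error $\eta+\bP[H\setminus H']$.

\paragraph{B. The main intermediate lemma.} Let $S$ be a set of vertices and let $\calU$ be a finite non-empty set. For every $u\in\calU$ and $x\in S$, we are given a non-empty set of edges $Q_u(x)$, disjoint from $D$, that we call a \textit{block}. We assume that, for each fixed $u$, any two blocks are equal or disjoint. We say that $x,y\in S$ are \textit{separated} if $Q_u(x)\ne Q_u(y)$ for every $u$. The \textit{value} of $x\in S$ is
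\[
\mathrm{Val}(x)=\frac1{|\calU|}\sum_{u\in\calU}\bP\big[x\lr T\mid\omega_{Q_u(x)}\big].
\]

\begin{lemma}\label{lem:main}
Let $0<2t\le v\le1$, and let $m,L$ be positive integers with $L\ge m/t^2$. Let $H$ be the event that $o$ is connected off $D$ to $L$ pairwise separated vertices of $S$ of value at least $v$. Then $H$ is glued to $T$ with strength $v-2t$ and error $|S|e^{-2mt^2}$.
\end{lemma}

One cannot simply condition on all the blocks and apply Theorem \ref{thm:KN}, because this may ruin precisely the vertices that are connected to $o$. We will condition on a sparse random set of blocks, and use the following lemma.

\begin{lemma}\label{lem:max}
Let $\zeta$ be a random variable with finitely many values, independent of $(\omega,\calG)$, and let $W$ be a set of edges that depends only on $\zeta$. Let $\calF=\sigma(\zeta,\omega_W,\omega_D,\calG)$ and
\[
Y_x=\bP[x\lr T\mid\calF],\qquad Y=\max\{Y_x: x\lr o\}.
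\]
If an event $H$ satisfies $\bE[Y1_H]\ge v\,\bP[H]$, then it is glued to $T$ with strength $v$ and error $0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:max}]
Let $y\in[0,1]$. Given $\calF$, the edges are independent, and the sets $T$ and $A=\{x:Y_x\ge y\}$ are deterministic. Since $\{o\lr A\}=\{Y\ge y\}$, Theorem \ref{thm:KN} gives
\[
\bP[Y\ge y,\ o\lr T]\ge y\,\bP[Y\ge y].
\]
For $y=v/2$, the hypothesis implies $\bP[Y\ge y]\ge\frac v2\bP[H]$, and we get the first inequality in \eqref{eq:glued}. For $y=1-\sqrt{1-v}$, Markov's inequality for $(1-Y)1_H$ gives $\bP[H,\,Y<y]\le\sqrt{1-v}$. Moreover, the display gives $\bP[Y\ge y,\,o\nlr T]\le\sqrt{1-v}$. The second inequality follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Choose $u\in\calU$ uniformly, and give each block of the form $Q_u(x)$ an independent uniform color in $\{1,\dots,m\}$. Let $\zeta$ consist of $u$ and of the colors, and let $\bE_\zeta$ denote integration over $\zeta$ only. Let $W_i$ be the union of the blocks of color $i$. For $x\in S$ and each value of $\zeta$, we define
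\[
U_i(x)=\bP\big[x\lr T\mid\omega_{Q_u(x)\cup W_i}\big],
\qquad
\beta(x)=\bE_\zeta[U_1(x)]=\bE_\zeta\Big[\frac1m\sum_{i=1}^mU_i(x)\Big].
\]
Given $\zeta$ and $\omega_{Q_u(x)}$, the variables $U_1(x),\dots,U_m(x)$ are independent, take values in $[0,1]$, and have mean $\bP[x\lr T\mid\omega_{Q_u(x)}]$. By Jensen's inequality for $\bE_\zeta$ and Hoeffding's lemma,
\[
\forall z>0,\quad \bE\big[e^{z(\mathrm{Val}(x)-\beta(x))}\big]\le e^{z^2/(8m)} .
\]
Taking $z=4mt$, we get $\bP[\beta(x)<\mathrm{Val}(x)-t]\le e^{-2mt^2}$. Let $H'$ be the event that $H$ holds and that $\beta(x)\ge\mathrm{Val}(x)-t$ for all $x\in S$. This event depends only on $\omega_{D^c}$, and $\bP[H\setminus H']\le|S|e^{-2mt^2}$.

We now define $Y$ as in Lemma \ref{lem:max}, with $W=W_1$. Fix $\omega_{D^c}\in H'$ and vertices $x_1,\dots,x_L$ as in the definition of $H$. Let $\overline Y$ be the integral of $Y$ over $(\omega_D,\calG)$, which is now a function of $\zeta$. Let $I_j$ be the indicator that $Q_u(x_j)$ has color $1$.

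We have $Y\ge Y_{x_j}$ whatever $(\omega_D,\calG)$ is, because $x_j$ is connected to $o$ off $D$. If $I_j=1$, then the integral of $Y_{x_j}$ over $(\omega_D,\calG)$ equals $U_1(x_j)$, so $\overline Y\ge U_1(x_j)$. Moreover, $U_1(x_j)$ does not depend on the color of $Q_u(x_j)$. Finally, $X=\sum_jI_j$ is binomial with parameters $L$ and $1/m$, because the $x_j$ are separated. Therefore,
\[
\frac Lm(v-t)\le\frac1m\sum_j\beta(x_j)=\bE_\zeta\Big[\sum_jI_jU_1(x_j)\Big]
\le\bE_\zeta\big[X\overline Y\big]\le\frac Lm\,\bE_\zeta\big[\overline Y\big]+\sqrt{\frac Lm}.
\]
Hence $\bE_\zeta[\overline Y]\ge v-2t$. We conclude by applying Lemma \ref{lem:max} to $H'$.
\end{proof}

\section{Proof of Theorem \ref{thm:arm}}\label{sec:proof}

We write $\Pro$ for $\Pro_{p_c}$, with a ghost field when needed, and $|x|$ for the sup norm. We let $\Lambda_r=[-r,r]^d\cap\Z^d$, $\Lambda_r(x)=x+\Lambda_r$ and $S^{+r}=S+\Lambda_r$. The \textit{edges of $S$} are those with both endpoints in $S$. If $E$ is an event, then $E_x$ is its translate by $x$. A \textit{box} is a product of integer intervals. Cutting each of its $2d$ faces by the coordinate hyperplanes through the center of the box covers its boundary by $d2^d$ flat boxes, which we call \textit{facets}.

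An \textit{environment} is a product measure $\bP$ on the edges of $\Z^d$, with finitely many non-zero parameters, together with a ghost field of any intensity. It is \textit{critical on $S$} if the edges of $S$ have parameter $p_c$. Fixing the states of some edges turns an environment into another one.

We will use the constants
\[
A_1=26d\cdot65^d+16,\qquad A_2=3A_1+6,\qquad A_3=A_1+12dA_2,
\]
and a multiple $J$ of $A_2$ such that $J\ge3A_3+16$.

\paragraph{A. The choice of a scale.} Let $c_0=c_0(d)>0$ be a small constant, to be chosen in Paragraph F. Let $n$ be a power of $2$, and assume that
\begin{equation}\label{eq:abs}
\theta_n\ge n^{-a/4},\qquad\text{where } a=c_0/\log\log n .
\end{equation}
We will reach a contradiction if $n$ is large. This implies Theorem \ref{thm:arm}, since $\theta_r$ is non-increasing in $r$. \textit{In the rest of the section, $n$ is assumed to be large enough in terms of $d$ and $c_0$.} In particular, $16Ja\le1$.

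Let $M_r(x)$ be the number of vertices connected to $x$ inside $\Lambda_r(x)$, and let $M_r=M_r(0)$. For $1\le r\le n$, let $\mu(r)$ be the least integer such that
\begin{equation}\label{eq:mu1}
\Pro\big[\Arm_r,\ M_r\le\mu(r)\big]\ge\theta_n/2 .
\end{equation}
For fixed $m$, the event $\Arm_r\cap\{M_r\le m\}$ decreases with $r$, so $\mu$ is non-decreasing. Moreover, $1\le\mu(r)\le(3r)^d$ and, by minimality,
\begin{equation}\label{eq:mu2}
\Pro\big[\Arm_r,\ M_r\ge\mu(r)\big]\ge\theta_r/2 .
\end{equation}

Let $R\in\{1,2,4,\dots,n\}$ maximize $f(r)=r\,\theta_r^{1/a}\mu(r)^{-1/(4d)}$. By \eqref{eq:abs}, we have $R\ge f(R)\ge f(n)\ge n^{1/3}$, and hence $\theta_R\ge\theta_n\ge R^{-a}$. For every power of two $r\le R$, the inequality $f(r)\le f(R)$ reads $(\theta_r/\theta_R)^{1/a}(\mu(R)/\mu(r))^{1/(4d)}\le R/r$. Both factors are at least $1$, so
\begin{equation}\label{eq:reg}
\theta_r\le(R/r)^a\,\theta_R\qquad\text{and}\qquad\mu(R)\le(R/r)^{4d}\mu(r).
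\end{equation}

\paragraph{B. The induction.} We say that $k$ is \textit{admissible} if it is a power of $2$ and $k\ge\log^2n$. Such a $k$ exceeds any given constant.

\begin{definition}
Let $b\ge w\ge1$ be integers. A \textit{set-up of width $w$ and range $b$} consists of:
\begin{itemize}
\item a box $B$ of diameter at most $10R$, a vertex $o\notin B^{+w}$, and an environment $\bP$ that is critical on $B^{+(w+b)}$;
\item a set of edges $D$ that contains no edge of $B^{+w}$, and a random subset $T$ of a fixed finite set of vertices, which is a function of $(\omega_D,\calG)$;
\item an event $E\subseteq\Arm_w$, determined by the edges and the ghost field in $\Lambda_b$, such that $E_x\subseteq\{x\lr T\}$ for every $x\in B^{+w}$.
\end{itemize}
\end{definition}

We consider the following two properties of an admissible $k$. The second one is defined only when $k^{4J}\le R$.

\begin{description}
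\item[$\Glue(k)$.] Every set-up of width $w\ge Rk^{-J}$ such that $\Pro[E]\ge\theta_R/k$ satisfies
\[
\bP[o\lr T]\ge k^{-3}\,\bP[o\lr B\text{ off }D]-1/R .
\]
\item[$\Pat(k)$.] There is a power of two $s\in[Rk^{-3J},Rk^{-2J}]$ such that the following holds. Let $\calA$ be an event determined by the edges of $\Lambda_s$, with $\Pro[\calA\cap\Arm_{2s}]\ge\theta_R/k^2$. Let $B$ be a box of diameter at most $10R$, let $\widehat B=B^{+Rk^{-J}}$, let $o\notin\widehat B$, and let $\bP$ be an environment that is critical on $\widehat B$. Let $H$ be the event that $o$ is connected to $k^{13}$ vertices $x$ for which $\calA_x$ holds, and whose cubes $\Lambda_s(x)$ are disjoint subsets of $\widehat B$. Then
\[
\bP[o\lr B,\ H^c]\le k^{13}e^{-k}.
\]
\end{description}

\begin{proposition}\label{prop:ind}
$\Glue(k)$ holds for every admissible $k$, and $\Pat(k)$ holds if moreover $k^{4J}\le R$.
\end{proposition}

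The proposition follows from the next two lemmas, in which $k$ is admissible and $k^{4J}\le R$.

\begin{lemma}\label{lem:PG}
Assume $\Pat(k)$, and let $\rho=s/k$. Consider a set-up of width $w\ge Rk^{-J}$, and let $V$ be the conditional $\Pro$-probability of $E$ given the edges of $\Lambda_\rho$. Let $v\in[k^{-2},1]$ be such that $\Pro[E,\,V\ge v]\ge2\theta_R/k^2$. Then the event $\{o\lr B\text{ off }D\}$ is glued to $T$ with error $1/R$ and strength
\[
v'=\Big(1-\frac{2d}k\Big)\frac v{2-v}-2k^{-3}\ \ge\ \frac v4 .
\]
\end{lemma}

\begin{lemma}\label{lem:GP}
If $\Glue(k^j)$ holds for every integer $j\ge4$, then $\Pat(k)$ holds.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:ind} by using Lemmas \ref{lem:PG} and \ref{lem:GP}]
First assume that $k^{4J}>R$, and take a set-up as in $\Glue(k)$. Every $x\in B$ satisfies
\[
\bP[x\lr T]\ge\Pro[E]\ge R^{-a}/k\ge k^{-5/4}.
\]
We use Lemma \ref{lem:max} with $W=\emptyset$ and $H=\{o\lr B\text{ off }D\}$. Fix $\omega_{D^c}\in H$ and a vertex $x\in B$ connected to $o$ off $D$. The integral of $Y$ over $(\omega_D,\calG)$ is at least that of $Y_x$, which is $\bP[x\lr T]$. So $H$ is glued with strength $k^{-5/4}$, and $\Glue(k)$ follows.

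For $k^{4J}\le R$, we argue by downward induction on $k$. Lemma \ref{lem:GP} gives $\Pat(k)$. The number $\rho=s/k$ is a power of $2$ and $\rho\ge Rk^{-4J}\ge1$, so \eqref{eq:reg} gives
\begin{equation}\label{eq:rho}
\theta_\rho\le k^{4Ja}\theta_R\le k^{1/4}\theta_R .
\end{equation}
Take a set-up as in $\Glue(k)$, and let $v=k^{-5/4}/2$. The variable $V$ vanishes outside $\Arm_\rho$, so
\[
\Pro[E,\,V<v]=\E[V1_{V<v}]\le v\theta_\rho\le\theta_R/(2k).
\]
Thus Lemma \ref{lem:PG} applies. Since $(v/4)^2/4\ge k^{-3}$, we obtain $\Glue(k)$.
\end{proof}

\paragraph{C. From patterns to gluing.} We apply Lemma \ref{lem:main} to a randomly shifted tiling. The random shift makes the value of a vertex compatible with translations.

\begin{proof}[Proof of Lemma \ref{lem:PG}]
For $u\in\calU=\{0,\dots,s-1\}^d$, tile $\Z^d$ by the cubes $u+sz+\calU$, $z\in\Z^d$. Let $Q_u(x)$ be the set of edges of the tile that contains $x$. Let $V_u=\Pro[E\mid\omega_{Q_u(0)}]$, and let $\calA$ be the event that the average of $V_u$ over $u\in\calU$ is at least $v'+2k^{-3}$. This event is determined by the edges of $\Lambda_s$.

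Call $u$ \textit{central} if the tile of $0$ contains $\Lambda_\rho$. The proportion of central $u$ is at least $1-2d/k$. For such a $u$, the conditional expectation of $1_E/V_u$ (set to $0$ outside $E$) given the edges of $\Lambda_\rho$ is at most $1$. Hence
\[
\E\big[1/V_u-1\ \big|\ E,\,V\ge v\big]\le1/v-1 .
\]
By convexity, the same holds with $V_u$ replaced by its average $\widetilde V$ over the central $u$. By Markov's inequality, $\widetilde V\ge v/(2-v)$ with conditional probability at least $1/2$, and in this case $\calA$ holds. Since $E\subseteq\Arm_{2s}$, we get $\Pro[\calA\cap\Arm_{2s}]\ge\theta_R/k^2$.

Let $S=\{x:\Lambda_s(x)\subseteq\widehat B\}$. If $x\in S$, then the blocks $Q_u(x)$ are disjoint from $D$, and $\calA_x$ implies $\mathrm{Val}(x)\ge v'+2k^{-3}$. Vertices with disjoint cubes $\Lambda_s(x)$ are separated. We apply $\Pat(k)$ in the environment where the edges of $D$ are closed, and then Lemma \ref{lem:main} with $t=k^{-3}$, $m=k^7$ and $L=k^{13}$. This shows that $\{o\lr B\text{ off }D\}$ is glued with strength $v'$ and error
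\[
k^{13}e^{-k}+(13R)^de^{-2k}.
\]
This is at most $1/R$, because $k\ge\log^2n$ and $R\le n$.
\end{proof}

\paragraph{D. Steering.} If $F$ is a facet of $\Lambda_\ell$, let $E^F$ be the event that $0$ is connected to $F$ inside $\Lambda_\ell$. By symmetry, $\Pro[E^F]\ge\theta_\ell/(d2^d)$.

\begin{lemma}\label{lem:steer}
Let $w,\ell$ be positive integers with $2dw\le\ell\le R$. Let $\bP$ be an environment that is critical on $\Lambda_{7\ell}(y)$, and let $o\notin\Lambda_{7\ell}(y)$. There are boxes $S_0,\dots,S_{2d}$, with $S_0=\Lambda_{4\ell}(y)$ and $S_{2d}\subseteq\Lambda_{3\ell}(y)$, that have the following property. For $j<2d$, $S_j$ is a union of $2^d$ boxes $B$, each of which forms a set-up of width $w$ and range $\ell$ with $T=S_{j+1}$, $D=\emptyset$ and $E=E^F$ for some facet $F$.
\end{lemma}

\begin{proof}
We may assume that $y=0$. Suppose that $S_j=\prod_q[-r_q,r_q]$ with all $r_q\ge2\ell$, and choose a coordinate $i$. For $\sigma\in\{-1,1\}^d$, let
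\[
B=\{x\in S_j:\forall q,\ \sigma_qx_q\ge0\},\qquad
F=\{x\in\Lambda_\ell:\sigma_ix_i=-\ell\text{ and }\forall q,\ \sigma_qx_q\le0\}.
\]
Then $B^{+w}+F$ is included in the box $S_{j+1}$ with half-sides $r_i-\ell+w$ and $r_q+w$, $q\ne i$. We choose each coordinate twice. All the half-sides stay in $[2\ell,5\ell]$, so $B^{+(w+\ell)}\subseteq\Lambda_{7\ell}$. At the end, they equal $2\ell+2dw\le3\ell$.
\end{proof}

The lemma can be iterated along a path, since $\Lambda_{3\ell}(y)\subseteq\Lambda_{4\ell}(y')$ when $|y-y'|\le\ell$.

\paragraph{E. From gluing to patterns.} We will use the following observation twice. Let $(\calF_i)$ be a filtration, let $X_i,Z_i\in\calF_i$ be events, and let $\kappa\in[4/R,1]$. Assume that, for every $i$,
\begin{equation}\label{eq:try}
\bP[Z_i\mid\calF_{i-1}]\ge\kappa\,\bP[X_i\mid\calF_{i-1}]-1/R .
\end{equation}
Distinguishing whether $\bP[X_i\mid\calF_{i-1}]\le1/2$ or not, we get $\bP[X_i\setminus Z_i\mid\calF_{i-1}]\le1-\kappa/4$. Therefore, for every interval of indices $I$,
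\begin{equation}\label{eq:amp}
\bP\big[\forall i\in I,\ X_i\setminus Z_i\text{ holds}\big]\le e^{-\kappa|I|/4}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:GP}]
Let $\ell_i=Rk^{-3J+iA_2}$ for $0\le i\le J/A_2$. By \eqref{eq:reg}, the product of the $J/A_2$ ratios $\mu(\ell_{i+1})/\mu(\ell_i)$ is at most $k^{12dJ}$. So there are consecutive terms $\ell$ and $r=k^{A_2}\ell$ such that
\begin{equation}\label{eq:doub}
\mu(r)\le k^{12dA_2}\mu(\ell).
\end{equation}
We prove $\Pat(k)$ with $s=16\ell$. Let $\calA$ be as in its statement.

\medskip
\noindent\textit{Step 1: heavy clusters are rare.} We claim that
\begin{equation}\label{eq:light}
\Pro\big[\Arm_s,\ M_{4s}\ge\mu(r)\big]\le k^{-A_1}\theta_R .
\end{equation}
Assume the contrary, and take a ghost field of intensity $1/\mu(r)$. The event $E=\Arm_s\cap\{0\lr\calG\text{ inside }\Lambda_{4s}\}$ then has probability at least $\theta_R/k^{A_1+1}$.

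Let $\calF_i$ be generated by the edges and the ghost field in $\Lambda_{12si}$. For $1\le i\le r/(12s)$, let $X_i=\Arm_{12si}$ and $Z_i=\{0\lr\calG\text{ inside }\Lambda_{12si}\}$. We condition on $\calF_{i-1}$ and close all the edges but those of $\Lambda_{12si}$. On $X_i$, the origin is connected to one of the $2d$ faces $B$ of $\Lambda_{12si-6s}$. Each face forms a set-up of width $s$ and range $4s$, with the event $E$, $o=0$, $D=\emptyset$ and $T=\calG\cap B^{+5s}$. We apply $\Glue(k^{A_1+1})$ to the face that is most likely to be reached, and obtain \eqref{eq:try} with $\kappa=k^{-3A_1-3}/(2d)$. Since $r/(12s)=k^{3A_1+6}/192$, \eqref{eq:amp} gives
\[
\Pro\big[\Arm_r,\ 0\nlr\calG\text{ inside }\Lambda_r\big]\le e^{-k}\le n^{-\log n}.
\]
By \eqref{eq:mu1}, the left-hand side is at least $\theta_n/(2e)$. This contradicts \eqref{eq:abs} and proves the claim.

\medskip
\noindent\textit{Step 2: a pattern is connected to many vertices in a prescribed direction.} Fix $\sigma\in\{-1,1\}^d$. We condition on a configuration of the edges of $\Lambda_s$ that belongs to $\calA$, and close all the edges but those of $\Lambda_{3s}$. Let $\bP$ be the resulting environment, and let $o=0$ and $w=Rk^{-4J}$.

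Let $\Gamma=\{y\in\ell\Z^d:|y|=2s\}$. This set has at most $65^d$ points, is connected by steps of length $\ell$, and contains $2s\sigma$. For $y\in\Gamma$, we have $\Lambda_{7\ell}(y)\subseteq\Lambda_{3s}\setminus\Lambda_s$. The cubes $\Lambda_{3\ell}(y)$, $y\in\Gamma$, cover the boundary of $\Lambda_{2s}$, so one of them is connected to $0$ with probability at least $\bP[\Arm_{2s}]/k$.

We go from this cube to $\Lambda_{3\ell}(2s\sigma)$ by applying Lemma \ref{lem:steer} along a path in $\Gamma$. There are at most $2d\cdot65^d$ moves. For each of them, a union bound over the $2^d$ boxes and $\Glue(k^4)$ give
\[
\bP[0\lr S_{j+1}]\ge k^{-13}\,\bP[0\lr S_j]-1/R .
\]
Next, we take a ghost field of intensity $1/\mu(\ell)$. By \eqref{eq:mu2}, the event $E=\Arm_\ell\cap\{0\lr\calG\text{ inside }\Lambda_\ell\}$ has probability at least $\theta_R/4$. We apply $\Glue(k^4)$ once more, with this event, $B=\Lambda_{3\ell}(2s\sigma)$ and $T=\calG\cap\Lambda_{5\ell}(2s\sigma)$. Altogether,
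\[
\bP[0\lr T]\ge k^{-A_1+3}\,\bP[\Arm_{2s}]-k/R .
\]
We integrate over the configuration in $\calA$. As $R\theta_R\ge R^{1/2}\ge k^{2J}$, we obtain
\[
\Pro\big[\calA,\ 0\lr T\text{ inside }\Lambda_{3s}\big]\ge k^{-A_1+1}\theta_R-k/R\ge2k^{-A_1}\theta_R .
\]
This event implies $\Arm_s$. By \eqref{eq:light}, its intersection with $\{M_{4s}<\mu(r)\}$ has probability at least $k^{-A_1}\theta_R$. Each vertex belongs to $\calG$ with probability at most $1/\mu(\ell)$, so
\begin{equation}\label{eq:sum}
\sum_{y\in\Lambda_{5\ell}(2s\sigma)}\Pro\big[\calA,\ M_{4s}<\mu(r),\ 0\lr y\text{ inside }\Lambda_{3s}\big]\ge\mu(\ell)\,k^{-A_1}\theta_R .
\end{equation}

\medskip
\noindent\textit{Step 3: reversing the point of view.} Let $\mathcal N$ be the number of vertices $x\in\Lambda_{5\ell}(-2s\sigma)$ such that $\calA_x$ holds, $M_{4s}(x)<\mu(r)$, and $x\lr0$ inside $\Lambda_{3s}(x)$. By translation invariance, $\E[\mathcal N]$ is the left-hand side of \eqref{eq:sum}. If $x$ and $x'$ are both counted, then $|x-x'|\le s$, so they are connected inside $\Lambda_{4s}(x)$. Hence $\mathcal N\le\mu(r)$.

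Let $E^\sigma$ be the event that $0$ is connected inside $\Lambda_{6s}$ to a vertex $x\in\Lambda_{5\ell}(-2s\sigma)$ for which $\calA_x$ holds. It contains $\{\mathcal N\ge1\}$, so \eqref{eq:doub} and \eqref{eq:sum} give
\begin{equation}\label{eq:far}
\Pro[E^\sigma]\ge\E[\mathcal N]/\mu(r)\ge k^{-A_3}\theta_R .
\end{equation}

\medskip
\noindent\textit{Step 4: collecting patterns.} Let $B$, $o$ and $\bP$ be as in $\Pat(k)$. Let $N=k^{3A_3+15}$ and $B_i=B^{+16s(N+1-i)}$ for $0\le i\le N$. We have $B_0\subseteq\widehat B$, because $s\le Rk^{-2J}$ and $J\ge3A_3+16$. Let $\calF_i$ be generated by the edges of $\Z^d\setminus B_i$. For $1\le i\le N$, we define:
\begin{itemize}
\item $X_i$, the event that $o$ is connected to $B_i^{+8s}$ inside $\Z^d\setminus B_i$;
\item $Z_i$, the event that $o$ is connected inside $\Z^d\setminus B_i$ to a vertex $x$ such that $\calA_x$ holds and $\Lambda_s(x)\subseteq B_{i-1}\setminus B_i$.
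\end{itemize}
We condition on $\calF_{i-1}$ and close the edges that have an endpoint in $B_i$. Let $B'$ be a facet of $B_i^{+8s}$, and let $\sigma$ be the sign vector of its orthant, seen from the center of this box. Let
\[
T=\big\{x\in(B')^{+6\ell}-2s\sigma:\ \calA_x\text{ holds}\big\},
\]
and let $D$ be the set of edges of $(B')^{+22\ell}-2s\sigma$. These edges determine $T$.

The set $B'-2s\sigma$ lies in $B_i^{+8s}$, at distance at least $2s=32\ell$ from its boundary. So the edges of $D$ lie in this box, at distance at least $10\ell$ from its boundary. Moreover, $(B')^{+(\ell+6s)}\subseteq B_{i-1}\setminus B_i$. It follows that $B'$, $T$, $D$ and $E^\sigma$ form a set-up of width $\ell$ and range $6s$, and that $\{o\lr T\}\subseteq Z_i$.

On $X_i$, by stopping a path at its first visit to $B_i^{+8s}$, we see that $o\lr B'$ off $D$ for one of the $d2^d$ facets $B'$. By \eqref{eq:far} and $\Glue(k^{A_3})$, inequality \eqref{eq:try} holds with $\kappa=k^{-3A_3}/(d2^d)$.

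We split $\{1,\dots,N\}$ into $k^{13}$ intervals of length $k^{3A_3+2}$. If $o\lr B$, then all the $X_i$ hold. If moreover each interval contains an index $i$ for which $Z_i$ holds, then $H$ holds. So \eqref{eq:amp} gives $\bP[o\lr B,\,H^c]\le k^{13}e^{-k}$.
\end{proof}

\paragraph{F. The end of the proof.} We fix $\delta>0$ such that $1-2\delta$ exceeds the critical probability of site percolation on $\Z^2$. Let $k$ be the smallest admissible number, so that $k^{4J}\le R$ and $\log k\le3\log\log n$. By Proposition \ref{prop:ind}, $\Pat(k)$ holds. With $\rho=s/k$ and $\eta=12Jc_0$, \eqref{eq:rho} gives
\begin{equation}\label{eq:flat}
\theta_R/\theta_\rho\ge k^{-4Ja}\ge1-\eta .
\end{equation}

Let $\ell=R/8$ and $w=Rk^{-J}$. For a facet $F$ of $\Lambda_\ell$, let $V^F$ be the conditional probability of $E^F$ given the edges of $\Lambda_\rho$. By \eqref{eq:flat} and Markov's inequality on $\Arm_\rho$, the conditional probability of $\Arm_\ell$ given these edges is at least $1-2\eta$ with probability at least $\theta_\rho/2$. In this case, the Harris inequality shows that some facet satisfies
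\[
V^F\ge v:=1-(2\eta)^{1/(d2^d)} .
\]
By symmetry, \textit{every} facet satisfies $\Pro[V^F\ge v]\ge\theta_\rho/(d2^{d+1})$. If $c_0$ is small, then $v\ge1/2$, and therefore $\Pro[E^F,\,V^F\ge v]\ge2\theta_R/k^2$.

Lemma \ref{lem:PG} thus applies to the $2d\cdot2^d$ set-ups of Lemma \ref{lem:steer}. By the second inequality in \eqref{eq:glued}, if $\bP$ is critical on $\Lambda_{7\ell}(y)$ and $o\notin\Lambda_{7\ell}(y)$, then
\begin{equation}\label{eq:high}
\bP\big[o\lr\Lambda_{4\ell}(y),\ o\nlr\Lambda_{3\ell}(y)\big]\le d2^{d+1}\big(2\sqrt{1-v'}+1/R\big)\le\delta^2/64 .
\end{equation}
This is where we choose $c_0$. We take it small enough for the last inequality to hold for large $n$, and so that $\eta^{1/(2d)}\le\delta$.

\medskip

It remains to build an infinite cluster. For $z\in\Z^2\times\{0\}^{d-2}$, the \textit{cell} $z$ is the set of edges whose lexicographically smaller endpoint belongs to $16\ell z+[-8\ell,8\ell)^d$, and we let $I_z=\Lambda_{3\ell}(16\ell z)$. Let $\Pi$ be the face $\{x_3=7\ell+1\}$ of $\Lambda_{7\ell+1}$. We take $o\in\Pi$, and condition on the event, of positive probability, that all the edges of $\Pi$ are open.

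We reveal cells one at a time. For an unrevealed cell $z$, let $H_z$ be the event that $o$ is connected to $I_z$ by edges of $z$ and of the revealed cells. We call $z$ \textit{ready} if the conditional probability of $H_z$ is at least $1-\delta$. A ready cell stays ready when other cells are revealed.

Initially, the cell $0$ is ready. Indeed, by independence and \eqref{eq:flat}, $\Lambda_\rho$ is connected to the boundary of $\Lambda_{7\ell+1}$ with probability at least $\theta_R/\theta_\rho\ge1-\eta$. By symmetry and the Harris inequality, it is connected to $\Pi$ inside this cube with probability at least $1-\eta^{1/(2d)}$.

When we reveal a ready cell $z$, we declare it \textit{good} if $H_z$ holds and if all its unrevealed neighbors are then ready. Let $z'$ be such a neighbor. Just before $z$ is revealed, consider the environment in which the revealed edges are fixed, the edges of $z$ and $z'$ keep their law, and all the other edges are closed. It is critical on the $16$ cubes $\Lambda_{7\ell}(16\ell z+j\ell(z'-z))$, $1\le j\le16$, none of which meets $\Pi$. By \eqref{eq:high}, the probability that $H_z$ holds and $o\nlr I_{z'}$ in this environment is at most $\delta^2/4$. By Markov's inequality, the probability that $H_z$ holds and that $z'$ is not ready once $z$ is revealed is at most $\delta/4$. So, given the past, $z$ is good with probability at least $1-2\delta$.

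We start with the cell $0$, and keep revealing unrevealed neighbors of good cells, which are always ready. By the standard comparison of such an exploration with site percolation on $\Z^2$ (\cite[Lemma 1]{GM90}), there are infinitely many good cells with positive probability. In this case, $o$ belongs to an infinite cluster contained in a slab, hence in a half-space. But by the theorem of Barsky, Grimmett and Newman \cite{BGN91}, a half-space almost surely contains no infinite cluster at $p_c$. So \eqref{eq:abs} fails for large $n$, and Theorem \ref{thm:arm} is proven. \qed

\section{Some limitations and some perspectives}\label{sec:persp}

\paragraph{A. The factor $\log\log n$.} We have not proven a power law. Proposition \ref{prop:ind} only requires $a$ to be a small constant. The choice $a=c_0/\log\log n$ is forced by \eqref{eq:flat}, because the induction stops when $k$ is a power of $\log n$. We use the bound $k\ge\log^2n$ to absorb several errors, of which the most serious is the union bound over $S$ in Lemma \ref{lem:main}.

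\paragraph{B. Other graphs.} Inequality \eqref{eq:van} holds on every transitive graph, and Section \ref{sec:gen} on every finite graph. Section \ref{sec:proof}, on the other hand, uses the polynomial growth of $\Z^d$ to choose $R$, and its symmetries to steer clusters. We do not obtain Theorem \ref{thm:main} for general transitive graphs.

\paragraph{C. A question.} Does Lemma \ref{lem:main} hold with an error that depends on the number of blocks, rather than on the number of vertices?

\end{document}
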